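\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}
\newenvironment{proof}{\par\indent\textit{Proof.\/}}{~\raisebox{-.2ex}{$\Box$}\par}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Bi}{\mathrm{Bi}}

\begin{document}

\title{Superpolynomial lower bounds for the cyclicity of hyperbolic polycycles
and for Abel equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} {\footnotesize We prove that the cyclicity of the hyperbolic
polycycles occurring in generic $k$-parameter families of vector fields on the
sphere grows faster than every power of $k$. We also prove that the number of
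isolated periodic solutions of $x'=A(t)x^3+B(t)x^2$, with $A$ and $B$
trigonometric polynomials of degree $n$, grows faster than every power of $n$.
Thus neither the local Hilbert--Arnold problem nor the Smale--Pugh problem has a
polynomial bound. Translations and dilations with slowly varying coefficients
allow us to write any sum of products of sparse polynomials as a limit of
displacements of short return maps. We then apply the recent disproof of the
real $\tau$-conjecture.}

\bigskip
\bigskip

\noindent{\Large \textbf{Introduction}}

\bigskip

This paper counts the fixed points of return maps which are long compositions
of simple maps of one variable. Such maps appear in two classical offshoots of
Hilbert's sixteenth problem:

\bigskip

i) \textit{The local Hilbert--Arnold problem.} Let $X_\mu$ be a $C^\infty$
family of vector fields on the sphere, with $\mu$ in a ball of $\R^k$. A
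polycycle $\gamma$ of $X_{\mu_0}$ has \textit{cyclicity} at least $D$ if, along
some sequence $\mu\to\mu_0$, the field $X_\mu$ has $D$ limit cycles tending to
$\gamma$ for the Hausdorff distance. The polycycle is \textit{elementary} if each
of its singular points has a nonzero eigenvalue, and \textit{hyperbolic} if they
are all hyperbolic saddles. One asks for the size of $E(k)$, the least bound for
the cyclicity of elementary polycycles which holds for a residual set of
families.

\bigskip

ii) \textit{The Smale--Pugh problem.} One asks for the size of $\A(n)$, the
supremum of the number of isolated $2\pi$-periodic solutions of the Abel equation
\begin{equation}\label{abel}
\frac{dx}{dt}=A(t)x^3+B(t)x^2,
\end{equation}
where $A$ and $B$ are real trigonometric polynomials of degree at most $n$.

\bigskip

Yu.~Ilyashenko and S.~Yakovenko \cite{IY} proved that $E(k)$ is finite, and
V.~Kaloshin \cite{KAL} that $E(k)\leq 2^{25k^2}$. When the number of singular
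points is fixed, there is a bound polynomial in $k$ \cite{KS}. The published
lower bounds known to us are linear: A.~Dukov \cite{DUK} obtains $N+1$ cycles
from $N$ saddles with $N+1$ parameters, and A.~Mourtada obtained five cycles from
four saddles (see \cite{PAN}). For equation (\ref{abel}), A.~Lins Neto \cite{LN}
showed that $\A(n)$ is unbounded. Here too the published lower bounds known to us
are linear: see \cite{HTV} and the survey \cite{GAS}. For the Hilbert number of
polynomial vector fields, which is a different quantity, a uniform bound has been
announced in \cite{OAI}, and lower bounds of order $n^{2.22}$ and $n^4$ are given
in \cite{LQS} and \cite{LUN}. We show that $E(k)$ and $\A(n)$ eventually exceed
every polynomial.

\bigskip

Our construction resembles one of E.~Paul \cite{PAUL}. He writes the
perturbations of a quasi-homogeneous Hamiltonian field $X_0$ in a basis $(X_0,R)$
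satisfying $[R,X_0]=\delta_0X_0$, and reduces their coefficients to functions of
the first integral. The remaining changes of variable $\exp(bR)$ multiply $X_0$
by a power of their dilation factor, and act on the coefficients as on vector
fields in one variable. He uses this action to simplify the coefficients. We use
a similar action to build complicated coefficients from simple ones.
Our basis is $X_0=\partial_\xi$, $R=\xi\partial_\xi$, and the part of the first
integral is played by a variable $x$ which varies very slowly with $\xi$. Then
$\exp(H(x)R)$ carries $F(x)X_0$ to $e^{H(x)}F(x)X_0$, up to a small error. In the
coordinate $\log\xi$ the field $R$ becomes a translation field, so the operation
can be repeated. Call \textit{word} a composition of increasing affine maps,
exponentials and logarithms. We obtain (see \ref{representation} for the precise
statement):

\bigskip

{\bf Representation lemma.} \textit{A function built from affine functions by
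sums and by products $e^HF$, arranged in levels, is after a change of variable a
limit of displacements $W-\id$ of words $W$. The lengths of these words add under
sums, and that of $H$ is counted twice in $e^HF$.}

\bigskip

The lemma applies to sums of products of sparse polynomials, with words of
polynomial length. P.~Koiran's real $\tau$-conjecture \cite{KOI} predicted that
such sums have polynomially many real roots. It has been disproved in the
preprint \cite{TAU}. This is the only recent result on which we rely, and it is
stated in \ref{tau}. It remains to turn words into return maps. We do so in the
two settings above:

\bigskip

1- Near a polycycle made of $N$ saddles, a rescaling turns the return map into a
composition of $N$ maps $a+cx^r$. This is a classical model (see \cite{MOU},
\cite{PAN}). We check that every such composition whose exponents have product
$1$ is reached in a stable way with $N+1$ parameters, and we obtain

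\bigskip

{\bf Theorem 1.} \textit{For every $q$ and every $k\geq k_0(q)$, there is a
nonempty open set of $C^\infty$ families of vector fields on the sphere with $k$
parameters, each of which contains a hyperbolic polycycle with $k-1$ saddles and
cyclicity at least $k^q$. In particular $E(k)/k^q\to\infty$ for every $q$.}

\bigskip

2- For equation (\ref{abel}) with suitable large coefficients, the return map is
concentrated at $n$ instants. At each of them it tends to an affine conjugate of
the map which sends a zero of a solution of the Airy equation to the next zero,
or of the inverse map. Five such maps suffice to approximate an exponential, a
logarithm or an affine map. This leads to

\bigskip

{\bf Theorem 2.} \textit{For every $q$ and every $n\geq n_0(q)$, there are real
trigonometric polynomials $A$ and $B$ of degree at most $n$ such that
$(\ref{abel})$ has at least $n^q$ isolated positive $2\pi$-periodic solutions. In
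particular $\A(n)/n^q\to\infty$ for every $q$.}

\bigskip

The failure of the real $\tau$-conjecture only provides examples of some sizes. A
last step (final amplification) composes one example with itself, and gives the
bounds for all large $k$ and $n$.

\bigskip

Several ingredients have earlier sources. Words in affine maps, exponentials and
logarithms, and their separation into levels, are familiar from the Dulac problem
(\cite{IL}, \cite{YEU}). The evaluation of a formula by a product of group
elements, in which auxiliary computations are done and then undone, goes back to
\cite{BC}. The Airy equation is the standard model for the passage through a fold
in singular perturbation theory \cite{MR}.

Our method does not approach Kaloshin's upper bound, and the true orders of
growth remain unknown. Can a word of length $\ell$ have exponentially many
isolated fixed points? By sections 4 and 5, a positive answer would give
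exponential lower bounds in both problems.

\pagebreak

\tableofcontents

\bigskip
\bigskip

\noindent {\Large \textbf{Notations}}

\bigskip

In sections 1, 4 and 5, a \textit{map} of one variable is an increasing analytic
diffeomorphism between open intervals of $\R$. A composition of maps is taken on
its natural domain, which is again an open interval. We write:

\begin{itemize}
\item $\ell$: the length of a word;
\item $p$ and $c$: the level and the cost of an expression;
\item $N$: the number of saddles, or of Airy maps, in a return map;
\item $M$: a parameter which tends to $+\infty$.
\end{itemize}

\section{Words and alternations}

\begin{defi}
A letter is one of the maps $x\mapsto ax+b$ $(a>0)$, $\exp$, $\log$. A word of
length $\ell$ is a composition of $\ell$ letters.
\end{defi}

The inverse of a word is a word of the same length.

\begin{defi}
A continuous function $F$ alternates $D$ times on an interval if this interval
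contains points $x_0<\cdots<x_D$ with $F(x_{i-1})F(x_i)<0$ for $i=1,\ldots,D$.
We denote by $Z(\ell)$ the supremum of the integers $D$ such that, for some word
$W$ of length at most $\ell$, the displacement $W-\id$ alternates $D$ times on the
domain of $W$.
\end{defi}

Let $\mathcal C$ be a set of maps. We say that a map $f$ is a \textit{limit} of
$\mathcal C$ if, on each compact interval of its domain, it is a uniform limit of
elements of $\mathcal C$ defined on that interval.

\begin{lem}\label{limits}
Let $f$ and $g$ be limits of $\mathcal C$ and $\mathcal C'$.

i) A limit of limits of $\mathcal C$ is a limit of $\mathcal C$.

ii) The map $g\circ f$ is a limit of $\mathcal C'\circ\mathcal C$, and $f^{-1}$ is
a limit of $\mathcal C^{-1}$.

iii) If $f-\id$ alternates $D$ times, so does $\tilde f-\id$ for some
$\tilde f\in\mathcal C$.
\end{lem}

\begin{proof}
Points i) and iii) follow from the definition. For $g\circ f$ on a compact
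interval $K$, approximate $g$ on a compact neighbourhood of $f(K)$, where it is
uniformly continuous. For $f^{-1}$ on $f(K)$, approximate $f$ on a compact
neighbourhood of $K$ and use the intermediate value theorem.
\end{proof}

\section{Translations and dilations with slow coefficients}

We first describe the functions which will serve as coefficients.

\begin{defi}\label{expr}
The sets $\E_p(c)$ of expressions of level $p\geq0$ and cost at most $c\geq1$ are
the smallest sets of functions on $\R$, increasing with $c$, such that:

a) affine functions belong to $\E_0(1)$, and constants to every $\E_p(1)$;

b) if $F\in\E_p(c)$ and $G\in\E_p(c')$, then $F+G\in\E_p(c+c')$;

c) if $H\in\E_p(c)$ and $F\in\E_{p+1}(c')$, then $e^HF\in\E_{p+1}(2c+c'+4)$.
\end{defi}

By induction on the construction, each $\E_p(c)$ is stable under multiplication
by real constants.

To the level $p$ we attach a coordinate $\xi_p$ on the half-line $x>0$, depending
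on $M$:
$$\xi_0(x)=Mx,\qquad \xi_{p+1}(x)=\exp\xi_p(x).$$
Since $\xi_p'\geq M$ on this half-line, the variable $x$ is slow:

\begin{rmq}\label{slow}
Let $x$ range over a compact subset of $(0,\infty)$ and $\eta$ over a bounded
set. For large $M$ we have $\xi_p(x)+\eta=\xi_p(\tilde x)$ with
$\tilde x=x+O(1/M)$, uniformly.
\end{rmq}

We say that a family of words $W=(W_M)$ \textit{represents} a continuous function
$F$ at level $p$ if, for each compact $K\subset(0,\infty)$, the word $W_M$ is
defined on $\xi_p(K)$ for large $M$ and satisfies
\begin{equation}\label{rep}
W_M(\xi_p(x))=\xi_p(x)+F(x)+o(1),\qquad W_M'(\xi_p(x))=1+o(1),
\end{equation}
uniformly for $x\in K$ as $M\to\infty$. In this section every $o(1)$ has this
meaning, and we omit the index $M$.

\begin{lem}[representation lemma]\label{representation}
Every $F\in\E_p(c)$ is represented at level $p$ by words of length at most $c$.
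Consequently, if $F$ alternates $D$ times on $(0,\infty)$, then $Z(c)\geq D$.
\end{lem}

\begin{proof}
We first check that if $U$ represents $H$ at level $p$, then $U^{-1}$ represents
$-H$. Let $C$ exceed $1+|H|$ on a compact neighbourhood of $K$. By (\ref{rep})
and remark \ref{slow}, for $x\in K$ and large $M$,
$$U(\xi_p(x)-C)<\xi_p(x)<U(\xi_p(x)+C).$$
Hence $\xi_p(x)=U(\xi_p(\tilde x))$ for some $\tilde x=x+o(1)$. Applying
(\ref{rep}) at $\tilde x$, we get
$$U^{-1}(\xi_p(x))=\xi_p(x)-H(x)+o(1),\qquad (U^{-1})'(\xi_p(x))=1+o(1).$$
We now follow the three rules of definition \ref{expr}.

a) The letter $\xi\mapsto(1+a/M)\xi+b$ represents $ax+b$ at level $0$. The
translation by $b$ represents the constant $b$ at every level.

b) Let $U$ and $V$ represent $F$ and $G$. By remark \ref{slow},
$U(\xi_p(x))=\xi_p(\tilde x)$ with $\tilde x=x+o(1)$. Thus
$G(\tilde x)=G(x)+o(1)$, and $V\circ U$ represents $F+G$.

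c) Let $U$ represent $H$ at level $p$, and let $V$ represent $F$ at level $p+1$.
Put
$$\widehat U=\exp\circ\, U\circ\log,\qquad W=\widehat U\circ V\circ\widehat U^{-1}.$$
The length of $W$ is at most $2(c+2)+c'$. At the point $\xi=\xi_{p+1}(x)$ we have
$\widehat U(\xi)=\xi\,e^{H(x)+o(1)}$, and therefore
\begin{equation}\label{dil}
\widehat U'(\xi)=\frac{\widehat U(\xi)}{\xi}\,U'(\log\xi)=e^{H(x)}+o(1).
\end{equation}
In the same way $(\widehat U^{-1})'(\xi)=e^{-H(x)}+o(1)$. Let
$\eta=\widehat U^{-1}(\xi)$. Since $\log\eta-\log\xi$ is bounded, remark
\ref{slow} at level $p$ gives $\eta=\xi_{p+1}(x+o(1))$. Hence
$$V(\eta)=\eta+F(x)+o(1),\qquad V'(\eta)=1+o(1).$$
By remark \ref{slow} at level $p+1$, every point between $\eta$ and $V(\eta)$ has
the form $\xi_{p+1}(x+o(1))$. So, by (\ref{dil}), $\widehat U'$ equals
$e^{H(x)}+o(1)$ on this whole segment. The mean value theorem and the chain rule
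give
$$W(\xi)-\xi=\widehat U(V(\eta))-\widehat U(\eta)=e^{H(x)}F(x)+o(1),
\qquad W'(\xi)=1+o(1).$$

Finally, if $F$ alternates at $0<x_0<\cdots<x_D$, then for large $M$ the
displacement of the representing word alternates at
$\xi_p(x_0)<\cdots<\xi_p(x_D)$.
\end{proof}

\bigskip

{\bf Example 1.} (The exponential):

Take $H=x$ and $F=1$. Then $\widehat U(\xi)=\xi^{1+1/M}$ and, at $\xi=e^{Mx}$,
$$W(\xi)=\bigl(\xi^{M/(M+1)}+1\bigr)^{1+1/M}=\xi+e^x+o(1).$$

\bigskip

{\bf Example 2.} (Sparse polynomials):

A function $e^{d(x-x_*)}b$ belongs to $\E_1(7)$. Hence, if $f$ is a polynomial
with at most $w$ monomials, $f(e^{x-x_*})$ belongs to $\E_1(7w)$. The degree of
$f$ and the size of its coefficients cost nothing.

\bigskip

{\bf Example 3.} (Products):

If $F$ and $G$ belong to $\E_p(c)$, then
\begin{equation}\label{product}
\eta^{-2}\bigl(e^{\eta(F+G)}-e^{\eta F}-e^{\eta G}+1\bigr)
\end{equation}
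belongs to $\E_{p+1}(8c+16)$, the four terms costing $4c+5$, $2c+5$, $2c+5$
and $1$. It tends to $FG$ as $\eta\to0$, uniformly on compact sets.

\section{Sums of products of sparse polynomials}

A real polynomial is of \textit{type} $(u,v,w)$ if it can be written
$$f=\sum_{i=1}^{u}\prod_{j=1}^{v}f_{ij},$$
where each real polynomial $f_{ij}$ has at most $w$ monomials. The real
$\tau$-conjecture \cite{KOI} asserts that, if $f\neq0$, the number of its distinct
real roots is bounded by a polynomial in $uvw$. We quote its negation.

\begin{thm}[\cite{TAU}, theorem 1.1 and section 5.1]\label{tau}
The real $\tau$-conjecture is false. That is, for every integer $q$ there is a
nonzero real polynomial, of some type $(u,v,w)$, with more than $(2uvw)^q$
distinct real roots.
\end{thm}

This theorem will be used only in section 6. The link with expressions is the
following.

\begin{prop}\label{sps}
Let $f\neq0$ be a polynomial of type $(u,v,w)$ with $\nu\geq5$ distinct real
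roots. There is an expression of cost at most $80uv^3w+1$ which alternates at
least $(\nu-3)/2$ times on $(0,\infty)$.
\end{prop}

\begin{proof}
Replacing $f(X)$ by $f(-X)$ if necessary, we may assume that $f$ has
$\nu_+\geq(\nu-1)/2$ positive roots. They bound $\nu_+-1$ consecutive gaps.
Replacing $f$ by $-f$ if necessary, we may assume that $f$ is positive on at least
half of these gaps. For small $\epsilon>0$, the function $f-\epsilon$ is negative
at the roots and positive at a point of each such gap. So it alternates at least
$\nu_+-1\geq(\nu-3)/2$ times on $X>0$. Put $X=e^{x-x_*}$, with $x_*$ so large
that all the points of alternation satisfy $x>0$.

Add factors equal to $1$, so that each product has $2^m<2v$ factors. By example
2, each factor belongs to $\E_1(c_0)$ with $c_0=7w$. Multiply the factors two by
two along a binary tree, using (\ref{product}). By induction on $j$, a product of
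$2^j$ factors is a limit, uniformly on compact sets, of elements of
$\E_{1+j}(c_j)$, where $c_{j+1}=8c_j+16$. We have
$$c_m\leq 8^m(7w+16/7)\leq 80v^3w.$$
Thus $f(e^{x-x_*})-\epsilon$ is a limit of elements of $\E_{1+m}(80uv^3w+1)$. A
close enough approximation has the same signs at the points of alternation.
\end{proof}

\section{Words as return maps of hyperbolic polycycles}

A \textit{chain} of length $N$ is a composition $f_N\circ\cdots\circ f_1$ of maps
$$f_j(x)=a_j+c_jx^{r_j}\qquad (x>0),$$
with $a_j\in\R$, $c_j>0$ and $r_j>0$. A fixed point is \textit{hyperbolic} if the
derivative there is different from $1$.

\begin{lem}\label{chain}
If $Z(\ell)\geq D\geq1$, there is a chain of length $N=\ell+3$, with
$r_1\cdots r_N=1$, which has $D$ hyperbolic fixed points.
\end{lem}

\begin{proof}
As $r\to\infty$, we have $(1+x/r)^r\to e^x$ and $r(x^{1/r}-1)\to\log x$. By lemma
\ref{limits}, there is a composition of increasing affine maps and of at most
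$\ell$ powers whose displacement alternates $D$ times. For any fixed $r>0$,
$$\frac{C}{r}\Bigl(\bigl(1+\frac{x}{C}\bigr)^r-1\Bigr)\to x\qquad (C\to\infty).$$
We may therefore insert further powers, with arbitrary exponents, without losing
the alternations. We do so until there are exactly $N$ powers, and choose the
last exponent so that the product of all the exponents is $1$. Conjugating by the
first affine map, we get a chain $P$ such that $P-\id$ alternates $D$ times on a
compact interval. On this interval the analytic function $P-\id$ has finitely
many critical values. After a small change of $a_N$, it still alternates $D$ times
and all its zeros there are simple.
\end{proof}

\bigskip

We recall the first term of the Dulac map (\cite{MOU}; see also \cite{MV}).
Consider a $C^\infty$ family of hyperbolic saddles, with $\mu$ in a compact set
and with eigenvalues $-\lambda^-(\mu)<0<\lambda^+(\mu)$. Put
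$\rho=\lambda^-/\lambda^+$. Take transversals to a stable and to an unstable
separatrix, with coordinates which vanish on these separatrices and are positive
on the side of the corner they form. The transition from the first transversal to
the second is, for small $s>0$,
\begin{equation}\label{dulac}
s\mapsto s^{\rho(\mu)}\bigl(\kappa(\mu)+\varphi(s,\mu)\bigr),
\end{equation}
where $\kappa$ is continuous and positive, and where $\varphi$ and
$s\,\partial_s\varphi$ tend to $0$ with $s$, uniformly in $\mu$.

\begin{prop}\label{polycycle}
Suppose that a chain of length $N\geq3$, with $r_1\cdots r_N=1$, has $D$
hyperbolic fixed points. Then there is a nonempty open set of $C^\infty$ families
on the sphere with $N+1$ parameters, each of which contains a hyperbolic polycycle
with $N$ saddles and cyclicity at least $D$.
\end{prop}

\begin{proof}
Fix $0<\eta<\min r_j$ such that the $D$ hyperbolic fixed points persist when each
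$r_j$ is changed by at most $\eta$, the $a_j$ and $c_j$ being unchanged. Indices
of sides, vertices and transversals are taken modulo $N$.

\medskip

\textit{The model family.} Take a convex polygon with vertices $S_1,\ldots,S_N$.
Let $l_j$ be an affine function which vanishes on the side $[S_j,S_{j+1}]$ and is
positive inside. Put $\lambda_j=(r_1\cdots r_j)^{-1}$, so that $\lambda_N=1$ and
$\lambda_{j-1}/\lambda_j=r_j$ for all $j$. Let $X$ be the vector field dual to
$$l_1\cdots l_N\sum_{j=1}^N\lambda_j\frac{dl_j}{l_j},$$
with its sign chosen so that it runs from $S_j$ to $S_{j+1}$. It is tangent to the
open sides and does not vanish on them. It has the first integral
$\prod l_j^{\lambda_j}$ inside the polygon, and $S_j$ is a hyperbolic saddle of
ratio $\lambda_{j-1}/\lambda_j=r_j$. Extend $X$ from a neighbourhood of the
polygon to the sphere. Choose a short transversal $\Sigma_j$ to each side
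$[S_j,S_{j+1}]$, with a coordinate increasing towards the interior.

For a field close to $X$, let $\rho_j$ be the ratio of the saddle close to $S_j$,
and put $\rho=\rho_1\cdots\rho_N$. Translate the coordinate on $\Sigma_j$ so that
it vanishes on the stable separatrix of $S_{j+1}$. Let $\beta_j$ be the coordinate
of the point where the unstable separatrix of $S_j$ meets $\Sigma_j$. By the
stable manifold theorem,
$$\Theta=(\beta_1,\ldots,\beta_N,\rho-1)$$
depends continuously on the field for the $C^1$ topology, and smoothly on the
parameters of a smooth family.

Consider the family $X+\sum_{j=1}^{N+1}\mu_jY_j$ defined as follows. For $j\leq N$,
the field $Y_j$ is a constant transverse field times a nonnegative bump function,
in a small flow box centred on the $j$-th side between $S_j$ and $\Sigma_j$. The
field $Y_{N+1}$ is $l_1\partial/\partial l_1$, in the coordinates $(l_N,l_1)$, times
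a bump function equal to $1$ near $S_1$. It is tangent to the two sides through
$S_1$ and changes exactly one eigenvalue. Thus $\beta_j$ vanishes when $\mu_j=0$,
the product $\rho$ depends only on $\mu_{N+1}$, and the differential of $\Theta$ at
$\mu=0$ is diagonal and invertible. After a change of parameters we have
$\Theta(\mu)=\mu$ on a cube $Q=[-\delta,\delta]^{N+1}$ interior to the parameter
ball. We take $\delta$ so small that $|\rho_j-r_j|<\eta$ on $Q$.

Every family $X_\mu$ close enough to this one satisfies, on $Q$,
\begin{equation}\label{open}
\|\Theta(\mu)-\mu\|_\infty<\delta/2,\qquad |\rho_j(\mu)-r_j|<\eta.
\end{equation}
These families form our open set. We fix one of them.

\medskip

\textit{The rescaling.} By (\ref{dulac}), the transition from $\Sigma_{j-1}$ to
$\Sigma_j$ is
$$\Delta_j(s)=\beta_j(\mu)+s^{\rho_j(\mu)}\bigl(\kappa_j(\mu)+\varphi_j(s,\mu)\bigr).$$
For small $\epsilon>0$ and $\mu\in Q$, define
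$$\epsilon_0=\epsilon,\qquad
\epsilon_j=c_j^{-1}\kappa_j(\mu)\,\epsilon_{j-1}^{\rho_j(\mu)}\qquad(j=1,\ldots,N).$$
These scales tend to $0$ with $\epsilon$, uniformly on $Q$. Moreover
$\epsilon_N=C(\mu)\epsilon^{\rho(\mu)}$, where $C$ is continuous, positive and
independent of $\epsilon$. We look for $\mu$ such that
\begin{equation}\label{tuning}
\beta_j(\mu)=a_j\epsilon_j\quad(j=1,\ldots,N),\qquad
\rho(\mu)-1=-\frac{\log C(\mu)}{\log\epsilon}.
\end{equation}
The last equation means that $\epsilon_N=\epsilon$. The system has the form
$\Theta(\mu)=R_\epsilon(\mu)$, where $R_\epsilon$ is continuous and tends uniformly
to $0$. By (\ref{open}), for small $\epsilon$ the function
$\mu\mapsto\mu-\Theta(\mu)+R_\epsilon(\mu)$ sends $Q$ into itself. Brouwer's theorem
gives a solution $\mu_\epsilon$ of (\ref{tuning}).

Choose a sequence $\epsilon\to0$ along which $\mu_\epsilon$ has a limit $\mu_0\in Q$.
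Then $\Theta(\mu_0)=0$, so $X_{\mu_0}$ has a hyperbolic polycycle $\gamma$ through
the $N$ saddles. For $\mu=\mu_\epsilon$ we have
$$\frac{\Delta_j(\epsilon_{j-1}x)}{\epsilon_j}
=a_j+c_jx^{\rho_j(\mu)}\Bigl(1+\frac{\varphi_j(\epsilon_{j-1}x,\mu)}{\kappa_j(\mu)}\Bigr).$$
This tends to $a_j+c_jx^{\rho_j(\mu_0)}$ in the $C^1$ topology on compact subsets of
$x>0$. Since $\epsilon_N=\epsilon$, the return map, read in the coordinate
$x=s/\epsilon$, tends in the $C^1$ topology to the chain with coefficients $a_j$,
$c_j$ and exponents $\rho_j(\mu_0)$. By the choice of $\eta$, this chain has $D$
hyperbolic fixed points. The return map has them too, for small $\epsilon$ in our
sequence.

A closed orbit on the sphere meets a transversal arc at most once, so we obtain
$D$ distinct hyperbolic limit cycles of $X_{\mu_\epsilon}$. They cross each
$\Sigma_j$ at a point of coordinate $O(\epsilon_j)$, and hence tend to $\gamma$.
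\end{proof}

\bigskip

A nonempty open set of families meets every residual set. Lemma \ref{chain} and
proposition \ref{polycycle} therefore give
\begin{equation}\label{EZ}
E(k)\geq Z(k-4)\qquad (k\geq5).
\end{equation}

\section{Words as return maps of Abel equations}

Let $F$ be a periodic function. On $x>0$, the change of unknown $1/x=F(t)+z$
transforms (\ref{abel}), with $A=-a$ and $B=-F'$, into
\begin{equation}\label{zeq}
\frac{dz}{dt}=\frac{a(t)}{F(t)+z},\qquad F(t)+z>0.
\end{equation}
We shall give $F$ a number of narrow wells. The model for one well is
\begin{equation}\label{well}
\frac{dz}{d\tau}=\frac{\alpha}{\tau^2+g+z},\qquad \tau^2+g+z>0,
\end{equation}
where $\alpha\neq0$ and $g$ are real constants.

For $\zeta\in\R$, consider a nonzero solution of $\omega''+\zeta\omega=0$ (the
variable being $\zeta$) which vanishes at the given point, and let $T(\zeta)$ be its
next zero. To describe $T$ we use the Airy functions (\cite{OLV}, chapter 11). Let
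$\vartheta$ be the continuous function such that
$$\tan\vartheta(\zeta)=\Ai(-\zeta)/\Bi(-\zeta),\qquad \vartheta(-\infty)=0.$$
The Wronskian relation gives $\vartheta'>0$, and the solutions oscillate at
$+\infty$. So $\vartheta$ is an analytic diffeomorphism from $\R$ onto
$(0,\infty)$, and
$$T(\zeta)=\vartheta^{-1}(\vartheta(\zeta)+\pi).$$
Thus $T$ maps $\R$ onto $(\zeta_0,\infty)$, where $\zeta_0=\vartheta^{-1}(\pi)$. Sturm's
comparison theorem at $+\infty$, and the asymptotics of $\Ai$ and $\Bi$ at the other
end, give
\begin{align}
T(\zeta)-\zeta&\sim\pi/\sqrt\zeta &&(\zeta\to+\infty),\label{plus}\\
T(\zeta)-\zeta_0&\sim\frac{\vartheta(\zeta)}{\vartheta'(\zeta_0)}
\sim\frac{\exp\bigl(-\frac43|\zeta|^{3/2}\bigr)}{2\vartheta'(\zeta_0)}
&&(\zeta\to-\infty).\label{minus}
\end{align}

\begin{defi}
An Airy map is a conjugate of $T$ or of $T^{-1}$ by an increasing affine map. For
$\alpha>0$ we put
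$$L_{\alpha,g}(z)=\alpha^{2/3}\,T\bigl(\alpha^{-2/3}(z+g)\bigr)-g,\qquad
L_{-\alpha,g}=L_{\alpha,g}^{-1}.$$
Every Airy map has one of these two forms.
\end{defi}

\begin{lem}\label{transition}
Let $z_-$ belong to the domain of $L_{\alpha,g}$. Equation $(\ref{well})$ has a unique
solution tending to $z_-$ as $\tau\to-\infty$. It is defined for all real $\tau$, is
monotone, and tends to $L_{\alpha,g}(z_-)$ as $\tau\to+\infty$.
\end{lem}

\begin{proof}
Changing $\tau$ into $-\tau$ changes the sign of $\alpha$. For $\alpha>0$, the
substitution $z+g=\alpha^{2/3}\zeta$, $\tau=\alpha^{1/3}\sigma$ reduces us to
$d\zeta/d\sigma=1/(\sigma^2+\zeta)$, that is, to the Riccati equation
$d\sigma/d\zeta=\sigma^2+\zeta$. Its solutions are the functions
$\sigma=-\omega'/\omega$, with $\omega''+\zeta\omega=0$. Exactly one of them has a pole
at a given point $\zeta_-$, and it runs from $-\infty$ to $+\infty$ on
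$(\zeta_-,T(\zeta_-))$. Along it, $y=\sigma^2+\zeta$ satisfies $dy/d\zeta=2\sigma y+1$
and is positive near $\zeta_-$. At a first zero of $y$ we would have both
$dy/d\zeta\leq0$ and $dy/d\zeta=1$. Hence $y>0$ throughout, $\sigma$ is increasing,
and its inverse function is the required solution.
\end{proof}

\begin{lem}\label{five}
Every letter is a limit of compositions of at most five Airy maps.
\end{lem}

\begin{proof}
We use lemma \ref{limits} throughout. For $s>0$ and $\zeta\in\R$, consider the Airy
map
$$K(x)=s\bigl(T(\zeta+x/s)-\zeta\bigr)=x+s\,(T-\id)(\zeta+x/s).$$
Let $b>0$, take $s=b\sqrt\zeta/\pi$, and let $\zeta\to+\infty$. By (\ref{plus}), $K$
tends to $x+b$. Taking inverses, we see that every nonzero translation is a limit
of Airy maps.

Since $T$ is increasing and bounded below, $\inf T'=0$. Since $T>\id$, we have
$\sup T'\geq1$. So for each $\lambda\in(0,1)$ there is a $\zeta$ with
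$T'(\zeta)=\lambda$. For this $\zeta$, as $s\to\infty$,
$$K(x)-s\bigl(T(\zeta)-\zeta\bigr)+b\to\lambda x+b.$$
Taking inverses again, we see that every increasing affine map is a limit of
compositions of at most two Airy maps.

Finally, by (\ref{minus}), as $C\to+\infty$,
$$\frac{T\bigl(-C+x/(2\sqrt C)\bigr)-\zeta_0}{T(-C)-\zeta_0}\to e^x.$$
The left side is $T$ composed on both sides with increasing affine maps. This gives
the exponential with five Airy maps, and the logarithm by inversion.
\end{proof}

\begin{prop}\label{abelreal}
Every composition $L_N\circ\cdots\circ L_1$ of $N\geq1$ Airy maps is a limit of
transition maps from $t=0$ to $t=2\pi$ of equations $(\ref{zeq})$, with $a$ and $F$
trigonometric polynomials of degree at most $N$.
\end{prop}

\begin{proof}
Write $L_j=L_{\alpha_j,g_j}$, and put
$$\Phi(t)=\frac{2}{N^2}(1+\cos Nt),\qquad t_j=\frac{(2j-1)\pi}{N}\qquad(j=1,\ldots,N).$$
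The intervals $I_j=\{|t-t_j|\leq\pi/N\}$ subdivide $[0,2\pi]$. On $I_j$ we have
$$\Phi(t)=(t-t_j)^2+O\bigl((t-t_j)^4\bigr),\qquad \Phi(t)\geq\frac{4}{\pi^2}(t-t_j)^2.$$
Choose trigonometric polynomials $\alpha$ and $G$ of degree at most $N$ such that
$\alpha(t_j)=\alpha_j$ and $G(t_j)=g_j$. Take
$$a=M\alpha,\qquad F=M^2\Phi+G.$$
It suffices to show that the transition over $I_j$ tends to $L_j$ as $M\to\infty$. In
the time $\tau=M(t-t_j)$, equation (\ref{zeq}) reads
\begin{equation}\label{wellM}
\frac{dz}{d\tau}=\frac{\alpha(t)}{M^2\Phi(t)+G(t)+z},\qquad |\tau|\leq M\pi/N.
\end{equation}
On compact subsets of $\{\tau^2+g_j+z>0\}$, its right side tends in the $C^1$
topology to that of (\ref{well}) with $(\alpha,g)=(\alpha_j,g_j)$.

Let $J$ be a compact interval in the domain of $L_j$, and let $J'$ be a compact
interval in this domain containing $J$ in its interior. Let $z$ range over a bounded
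interval which contains $J'$ and $L_j(J')$ in its interior. If $\tau_0$ is large and
$|\tau|\geq\tau_0$, the denominators of (\ref{well}) and (\ref{wellM}) are at least
$\tau^2/3$. So, on each of the two tails $|\tau|\geq\tau_0$, the solutions of either
equation vary by $O(1/\tau_0)$, independently of $M$.

Start a solution of (\ref{wellM}) from $z_0\in J$ at the left end of $I_j$. It reaches
$\tau=-\tau_0$ at a point $z_0+O(1/\tau_0)$. The solution of (\ref{well}) through this
point has a limit $z_0+O(1/\tau_0)\in J'$ at $-\infty$. By lemma \ref{transition}, it
exists for all $\tau$, and its value at $\tau_0$ is
$$L_j\bigl(z_0+O(1/\tau_0)\bigr)+O(1/\tau_0).$$
For fixed $\tau_0$, these solutions of (\ref{well}) stay in a compact subset of
$\{\tau^2+g_j+z>0\}$ while $|\tau|\leq\tau_0$. By continuous dependence, the solution of
(\ref{wellM}) exists on $[-\tau_0,\tau_0]$ for large $M$, and differs there from that of
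(\ref{well}) by $o(1)$, uniformly in $z_0$. It then varies by $O(1/\tau_0)$ on the right
tail. We conclude by letting $M$, and then $\tau_0$, tend to infinity.
\end{proof}

\bigskip

Suppose that $Z(\ell)\geq D\geq1$. By lemmas \ref{limits} and \ref{five} and
proposition \ref{abelreal}, there is an equation (\ref{zeq}), with $a$ and $F$ of degree
at most $5\ell$, whose transition map $P$ is defined on an interval where $P-\id$
alternates $D$ times. As $P$ is analytic and is not the identity, it has at least $D$
isolated fixed points. As $F$ is periodic, they correspond to isolated positive periodic
solutions $x=1/(F+z)$ of (\ref{abel}). Hence
\begin{equation}\label{AZ}
\A(n)\geq Z(\lfloor n/5\rfloor)\qquad(n\geq5).
\end{equation}

\section{Final amplification}

So far one sum of products gives one word. We now derive from it words of all lengths,
using the fact that expressions can be substituted into one another.

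\begin{lem}\label{subst}
If $F\in\E_p(c)$ and $G\in\E_{p'}(c')$, then $F\circ G\in\E_{p+p'}\bigl(c(c'+1)\bigr)$.
\end{lem}

\begin{proof}
We argue by induction on the construction of $F$. A constant remains a constant, and
$ax+b$ becomes $aG+b\in\E_{p'}(c'+1)$. Rule b) is compatible with multiplying all costs
by $c'+1$. So is rule c), since $4\leq4(c'+1)$.
\end{proof}

\begin{lem}\label{amplify}
Suppose that $F\in\E_p(c)$ alternates $D\geq2$ times on $(0,\infty)$. Then, for all
$\ell\geq c+2$,
$$Z(\ell)\geq D^{-1}\ell^{\,\log D/\log(c+2)}.$$
\end{lem}

\begin{proof}
Let $x_0<\cdots<x_D$ be points of alternation, and $I=[x_0,x_D]$. For large $\lambda$, the
values of $G=x_0+\lambda F\in\E_p(c+1)$ at these points lie outside $I$, alternately on
one side and on the other. Put $F_1=F$ and $F_{j+1}=F_j\circ G$. By lemma \ref{subst},
$F_j$ is an expression of cost at most $(c+2)^j$.

We claim that $F_j$ alternates $D^j$ times on $I$. Suppose that it does so at
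$y_0<\cdots<y_m$, with $m=D^j$. On each of the $D$ intervals $(x_{i-1},x_i)$, the function
$G$ takes the values $y_0,\ldots,y_m$ successively, in increasing or decreasing order, and
the order is reversed from one interval to the next. Join these $D$ lists of points,
dropping the first point of each list except the first. Then $F_j\circ G$ alternates $Dm$
times at the remaining points, which proves the claim.

By lemma \ref{representation}, $Z((c+2)^j)\geq D^j$. It remains to take
$j=\lfloor\log\ell/\log(c+2)\rfloor$.
\end{proof}

\bigskip

Combining this with the previous sections, we reach the

\begin{thm}[Growth of the number of fixed points]\label{growth}
\mbox{}

i- Let $f\neq0$ be a real polynomial of type $(u,v,w)$ with $\nu\geq7$ distinct real
roots. Then
$$\liminf_{\ell\to\infty}\frac{\log Z(\ell)}{\log\ell}\ \geq\
\frac{\log\bigl((\nu-3)/2\bigr)}{\log(83uv^3w)},$$
and the same inequality holds with $E$ or $\A$ in place of $Z$.

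ii- For every $q$, we have $Z(\ell)\geq\ell^q$ for all large $\ell$.
\end{thm}

\begin{proof}
Point i- follows from proposition \ref{sps} and lemma \ref{amplify}, and then from
(\ref{EZ}) and (\ref{AZ}).

For ii-, let $m\geq3$. Theorem \ref{tau} gives a polynomial with $\nu>s^m$ roots, where
$s=2uvw\geq2$. We have
$$(\nu-3)/2\geq(s^m-2)/2\geq s^{m-2},\qquad 83uv^3w\leq11s^3\leq s^7.$$
So the lower limit in i- is at least $(m-2)/7$, and $m$ is arbitrary.
\end{proof}

\bigskip

Theorem 1 follows from ii-, lemma \ref{chain} and proposition \ref{polycycle}, with
$\ell=k-4$. Theorem 2 follows from ii- and the argument which gave (\ref{AZ}), with
$\ell=\lfloor n/5\rfloor$.

\medskip

We close with three comments.

\medskip

i-) Theorem \ref{tau} enters only in point ii-. The inequalities (\ref{EZ}) and (\ref{AZ})
and point i- do not depend on it. They transfer any lower bound for the real roots of sums
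of products of sparse polynomials to both problems, with a polynomial loss in the size.

\medskip

ii-) Put $K_0=1$ and $K_j=c_jK_{j-1}^{r_j}$. Dividing the $j$-th intermediate value of a
chain by $K_j$, we bring its fixed point equation to the form
$$b_N+\bigl(b_{N-1}+\cdots(b_2+(b_1+x^{r_1})^{r_2})^{r_3}\cdots\bigr)^{r_N}=bx,$$
with $b_j=a_j/K_j$ and $b=1/K_N$. Upper bounds for the number of its solutions are studied
by D.~Panazzolo in \cite{PAN}. By lemma \ref{chain} and theorem \ref{growth}, the largest
number of simple solutions grows faster than every power of $N$.

\medskip

iii-) Theorem 2 also holds in the other form of the problem considered in \cite{LN}, where
$A$ and $B$ are ordinary polynomials and one counts the isolated solutions with
$x(0)=x(1)$. In the proof of proposition \ref{abelreal}, take $t_j=j/(N+1)$ and
$\Phi=\prod(t-t_j)^2$, so that $\Phi(0)=\Phi(1)$. Subdivide $[0,1]$ into intervals $I_j$
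each containing one $t_j$ in its interior. Put $e_j=(\Phi''(t_j)/2)^{1/2}$, and interpolate
so that $\alpha(t_j)=e_j\alpha_j$, $G(t_j)=g_j$ and $G(0)=G(1)$. The same proof applies in
the time $\tau=Me_j(t-t_j)$, with other constants in the estimate of the tails. It gives
coefficients of degree at most $2N$.

\end{document}
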